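\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.25in]{geometry}

\title{Donaldson invariants and instanton L-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Ib}{\bar{I}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\cptwo}{\overline{\mathbb{CP}}{}^2}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\begin{abstract}
We prove that the Donaldson invariants of a closed 4-manifold vanish if it can be cut along an instanton L-space into two pieces with $b^+>0$. We also give a sharp bound on the rank of the matrix of coefficients of a Donaldson series in terms of the framed instanton homology of a separating rational homology sphere. As applications, we show that every weak symplectic filling of an instanton L-space is negative definite, confirming an expectation of Baldwin and Sivek, and that no instanton L-space carries a coorientable taut foliation. In place of an equivariant Floer theory for rational homology spheres, our proofs use connected sums with $0$-surgeries on instanton L-space knots.
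\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Much of what Floer homology says about a 3-manifold is learned by placing it inside a closed 4-manifold. If the invariants of the 4-manifold are nonzero, then the Floer homology of the 3-manifold must be large enough to carry them. This is how taut foliations and symplectic fillings enter the subject. In this paper we ask how large it must be in the instanton setting.

Framed instanton homology assigns a $\Z/2\Z$-graded complex vector space $I^\#(Y,\lambda)$ to a closed 3-manifold $Y$ and a multicurve $\lambda\subset Y$. We omit $\lambda$ when it is empty. For a rational homology sphere its Euler characteristic is $|H_1(Y;\Z)|$ \cite{scaduto}, so that
\begin{equation}\label{eq:dim}
\dim I^\#(Y,\lambda)=|H_1(Y;\Z)|+2\dim I^\#_\odd(Y,\lambda).
\end{equation}

\begin{definition}
A rational homology sphere $Y$ is an \emph{instanton L-space} if $I^\#_\odd(Y)=0$.
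\end{definition}

The corresponding notion in Heegaard Floer homology owes much of its importance to the following theorem of Ozsv\'ath and Szab\'o; see \cite{kmos} for the monopole version.

\begin{theorem}[\cite{os-genus}]\label{thm:os}
A Heegaard Floer L-space carries no coorientable taut foliation, and each of its weak symplectic fillings is negative definite.
\end{theorem}

Baldwin and Sivek stated in \cite[\S4]{bs-genus} that they expect the second assertion to hold for instanton L-spaces. Both assertions are predicted by Kronheimer and Mrowka's conjectural isomorphism between the two theories \cite{km-excision}.

\begin{question}\label{q:main}
Does Theorem~\ref{thm:os} hold for instanton L-spaces?
\end{question}

For integer homology spheres one can appeal to the classical gluing theory of \cite{donaldson-book}, as in the proof of Property P \cite{km-p}. Rational homology spheres are harder, because of their abelian flat connections. Alfieri, Baldwin, Dai, and Sivek \cite{abds} treated Seifert fibered spaces by computing $I^\#$ and comparing it with Heegaard Floer homology. Baldwin and Sivek \cite[Proposition~4.3]{bs-genus} proved negative definiteness for simply connected fillings of those instanton L-spaces which are $SU(2)$-abelian and satisfy a nondegeneracy condition.

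We answer Question~\ref{q:main} in full, without any comparison to another Floer theory.

\begin{theorem}\label{thm:fillings}
Suppose an instanton L-space $Y$ is a boundary component of a connected weak symplectic filling $W$. Then $\partial W=Y$ and $b^+(W)=0$.
\end{theorem}

\begin{theorem}\label{thm:foliations}
Suppose a rational homology sphere $Y$ carries a coorientable taut foliation. Then
\[ \dim I^\#(Y,\lambda)\geq |H_1(Y;\Z)|+2 \]
for every multicurve $\lambda$. In particular, $Y$ is not an instanton L-space.
\end{theorem}

Recall that $Y$ is \emph{$SU(2)$-abelian} if every homomorphism $\rho:\pi_1(Y)\to SU(2)$ has abelian image. Such a rational homology sphere has \emph{cyclically finite} fundamental group if, for each $\rho$, the cover corresponding to $\ker(\operatorname{ad}\rho)$ is a rational homology sphere. It is then an instanton L-space \cite[Theorem~4.6]{bs-stein}. We can therefore drop simple connectivity from \cite[Proposition~4.3]{bs-genus}.

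\begin{corollary}\label{cor:su2}
An $SU(2)$-abelian rational homology sphere with cyclically finite fundamental group carries no coorientable taut foliation, and all of its weak symplectic fillings are negative definite.
\end{corollary}

\begin{remark}
We do not know how to remove the cyclic finiteness hypothesis from Corollary~\ref{cor:su2}. None of our other results needs a nondegeneracy assumption.
\end{remark}

\subsection{Splitting Donaldson invariants}

The theorems above come from a statement about arbitrary smooth 4-manifolds. Suppose that
\begin{equation}\label{eq:split}
X=X_1\cup_Y X_2,\qquad b^+(X_1)>0,\quad b^+(X_2)>0,
\end{equation}
is a closed, connected 4-manifold split along a rational homology sphere $Y=\partial X_1$. Fix $w\in H^2(X;\Z)$, and let $\lambda\subset Y$ be Poincar\'e dual to $w|_Y$. Our main result extends Donaldson's vanishing theorem for connected sums \cite{donaldson-poly}, which is the case $Y=S^3$.

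\begin{theorem}\label{thm:vanishing}
If $I^\#_\odd(Y,\lambda)=0$, then the Donaldson invariant $D^w_X$ is identically zero.
\end{theorem}

Here $\pi_1(X)$ and $b_1(X)$ are arbitrary, and $X$ is not assumed to have simple type.

When $X$ does have simple type and $b_1(X)=0$, we can say more. In that case Kronheimer and Mrowka's structure theorem \cite{km-structure} gives a finite sum
\begin{equation}\label{eq:structure}
D^w_X\big((1+\tfrac{x}{2})e^{h}\big)=e^{h\cdot h/2}\sum_K a_K\,e^{K(h)},\qquad h\in H_2(X;\C),
\end{equation}
where $x$ is the class of a point. Each basic class $K$ is determined by its restrictions $K_1$ and $K_2$ to $H_2(X_1;\C)$ and $H_2(X_2;\C)$. The coefficients therefore form a matrix $(a_{K_1,K_2})$.

\begin{theorem}\label{thm:rank}
If $X$ has simple type and $b_1(X)=0$, then
\[ \rank\,(a_{K_1,K_2})\leq \dim I^\#_\odd(Y,\lambda). \]
\end{theorem}

\begin{remark}
The bound is sharp. The K3 surface splits as in \eqref{eq:split} along $\Sigma(2,3,7)$, and both sides of the inequality are then equal to $1$.
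\end{remark}

\subsection{On the proof of Theorem~\ref{thm:vanishing}}

The proofs of Theorem~\ref{thm:os} in \cite{os-genus,kmos} use a Floer group which is a module over a polynomial ring. A 4-manifold with $b^+>0$ defines a torsion element of this module, while the module of an L-space has no torsion. The natural instanton counterpart is the equivariant homology of Daemi and Miller Eismeier \cite{dme}. However, they list a connected sum formula and the construction of polynomial invariants for that theory as open problems, and these are the tools such a proof would need.

We replace the missing module by finite approximations, which we obtain from Baldwin and Sivek's work on L-space surgeries \cite{bs-lspace}. By decomposing cobordism maps according to basic classes, they showed that for an instanton L-space knot $K$, each eigenspace of the Seifert surface acting on $I^\#_\odd(S^3_0(K),\mu)$ is at most one-dimensional. They applied this to the top eigenvalue, to prove that $K$ is fibered. We apply it to the eigenvalue $0$. There it implies that a summand of the ordinary instanton homology of $S^3_0(K)$ is a cyclic module
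\[ \C[v]/(v^b),\qquad v=\mu(\pt)-2, \]
and torus knots realize every length $b$. Write $B_b$ for such a $0$-surgery.

The corresponding summand for $Y\#B_b$ plays the role of the missing module reduced modulo $v^b$. We cannot compute it from a connected sum formula, since $Y$ has reducible flat connections. We can, however, apply Fukaya's connected sum theorem to $Y\#B_a\#B_b$ in two different ways. Comparing the answers shows that if $Y$ is an instanton L-space and $b$ is large, then all cyclic summands for $Y\#B_b$ are long.

On the other hand, $X_1$ defines an element of this module which is killed by a power of $v$ that does not depend on $b$. This element must then be divisible by a high power of $v$. A last use of Fukaya's theorem shows that the contribution of $X_1$ to any closed 4-manifold is zero. That step composes with an injective cobordism map in order to reach a more convenient 3-manifold, a device also used in \cite[\S5]{bs-lspace}.

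\subsection{Organization}

We collect background in \S\ref{sec:background}. In \S\ref{sec:cyclic} we construct the cyclic modules, and in \S\ref{sec:sums} we study their connected sums with a rational homology sphere. We prove Theorem~\ref{thm:vanishing} in \S\ref{sec:vanishing} and Theorem~\ref{thm:rank} in \S\ref{sec:rank}. Theorems~\ref{thm:fillings} and \ref{thm:foliations} are deduced in \S\ref{sec:symplectic}.

\section{Background}\label{sec:background}

This section fixes notation and states the results we will use. Our conventions agree with those of \cite{km-excision} and \cite[\S2]{bs-lspace}.

\subsection{Conventions}

Manifolds are smooth, compact, and oriented. Floer groups have coefficients in $\C$, and \emph{eigenspace} always means generalized eigenspace. A finite-dimensional $\C[v]$-module on which $v$ is nilpotent is a direct sum of cyclic modules $\C[v]/(v^\ell)$. We call these its \emph{blocks}, and we call $\ell$ the \emph{length} of a block.

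\subsection{Instanton Floer homology}

An \emph{admissible pair} $A$ consists of a closed, connected 3-manifold and a multicurve having odd intersection with some closed surface. We usually leave the multicurve out of the notation. The instanton homology $I(A)$ is finite-dimensional, with a relative $\Z/8\Z$-grading and a canonical $\Z/2\Z$-grading. Up to isomorphism it depends only on the mod $2$ homology class of the multicurve. It carries commuting operators $u=\mu(\pt)$ of degree $-4$, and $\mu(\Sigma)$ of degree $-2$ for each closed surface $\Sigma$.

\begin{theorem}[{\cite{munoz}, \cite[\S7]{km-excision}}]\label{thm:eigenvalues}
If $\Sigma\subset A$ is connected of genus $g\geq1$, then each simultaneous eigenvalue of $(\mu(\Sigma),u)$ has the form $(i^r\cdot 2k,(-1)^r\cdot 2)$ with $0\leq k\leq g-1$. If $A=\Sigma\times S^1$, with multicurve $\{\pt\}\times S^1$, then the $(2g-2,2)$-eigenspace is one-dimensional.
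\end{theorem}

In particular, $u^2-4$ is nilpotent. Multiplication by $e^{\pi i d/4}$ in degree $d$ is an automorphism which exchanges the two eigenspaces of $u$.

\begin{definition}
A \emph{marked pair} is an admissible pair $A$ together with a finite, possibly empty, collection of closed surfaces. We write $\Ib(A)\subset I(A)$ for the simultaneous eigenspace on which $u$ has eigenvalue $2$ and $\mu(\Sigma)$ has eigenvalue $0$ for each marked surface $\Sigma$. It is a $\Z/2\Z$-graded $\C[v]$-module, with $v=u-2$ nilpotent.
\end{definition}

A connected sum inherits the multicurves and marked surfaces of its summands. We regard $T^3=T^2\times S^1$ as an admissible pair with no marked surfaces, so that $\Ib(T^3)\cong\C$. For any closed, connected $Y$ and any multicurve $\lambda$, the framed instanton homology is
\[ I^\#(Y,\lambda)=\Ib(Y\#T^3). \]
The operator $v$ is zero on this group, by \cite[Theorem~9]{froyshov}. Its Euler characteristic is $|H_1(Y;\Z)|$ if $b_1(Y)=0$, and is zero otherwise \cite[Corollary~1.4]{scaduto}.

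\subsection{Cobordism maps}

For a 4-manifold $V$, let
\[ \bA(V)=\operatorname{Sym}^*\big(H_0(V;\C)\oplus H_2(V;\C)\big)\otimes\Lambda^*H_1(V;\C). \]
Suppose $V$ is connected and carries a properly embedded surface $\nu$, and that $\partial V$ is a nonempty union of admissible pairs. Each $z\in\bA(V)$ then determines a map from the tensor product of the Floer groups of the incoming ends to that of the outgoing ends. We use the following standard properties \cite{donaldson-book,km-excision}.
\begin{itemize}
\item Multiplying $z$ by the class of a point or surface lying in an end has the same effect as applying the corresponding operator $\mu$ at that end.
\item Gluing two such manifolds along one boundary component composes the maps, up to sign. If the result is closed and has $b^+>1$, the composite is its Donaldson invariant, up to a nonzero normalizing constant.
\item The group $I(-A)$ is dual to $I(A)$, and turning a cobordism around replaces its map by the adjoint.
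\item If $V$ has one incoming end $A_0$ and one outgoing end $A_1$, and $z$ has even degree, then the map has degree
\begin{equation}\label{eq:degree}
-\tfrac32\big(\chi(V)+\sigma(V)\big)+\tfrac12\big(b_1(A_1)-b_1(A_0)\big)\pmod 2 .
\end{equation}
\end{itemize}

We also use the blow-up formulas for closed manifolds \cite{fs-blowup}. If $e$ is the exceptional class of $\tilde X=X\#\cptwo$, then
\begin{equation}\label{eq:blowup}
D^w_{\tilde X}(z)=D^w_X(z)\quad\text{and}\quad D^{w+e}_{\tilde X}(ez)=\pm D^w_X(z)
\end{equation}
for $z\in\bA(X)$. If $X$ has simple type then so does $\tilde X$, and each basic class $K$ gives rise to two basic classes $K\pm e$, with coefficients $\frac12a_K$ up to signs independent of $K$.

\subsection{The surgery exact triangle}

Let $K$ be a framed knot in a closed, connected 3-manifold $Y$, with meridian $\mu$, and let $\lambda$ be a multicurve in its exterior. For any marked pair $B$, Floer's exact triangle \cite[Theorem~2.1]{scaduto} restricts to an exact triangle
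\begin{equation}\label{eq:triangle}
\dots\to\Ib\big((Y,\lambda)\#B\big)\to\Ib\big((Y_0(K),\lambda\cup\mu)\#B\big)\to\Ib\big((Y_1(K),\lambda)\#B\big)\to\dots,
\end{equation}
because the 2-handles are attached away from the marked surfaces. The degrees of the three maps have odd sum. By \eqref{eq:degree}, their parities do not depend on $B$.

\subsection{The connected sum theorem}

Given admissible pairs $A$ and $B$, let
\[ j:I(A)\otimes I(B)\to I(A\#B)\quad\text{and}\quad p:I(A\#B)\to I(A)\otimes I(B) \]
be the maps induced by the 1-handle and 3-handle cobordisms. Fukaya's theorem \cite{fukaya}, in the form proved by Scaduto for admissible pairs, identifies the Floer complex of $A\#B$ with a mapping cone. The components of this identification which involve no holonomy condition are the chain maps defining $j$ and $p$. On homology it reads as follows.\footnote{The sign in the first map depends on conventions. Ours is dictated by the identity $j(u\alpha\otimes\beta)=j(\alpha\otimes u\beta)$.}

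\begin{theorem}[{\cite[\S9]{scaduto}}]\label{thm:fukaya}
There is an exact triangle
\[ \dots\to I(A)\otimes I(B)\xrightarrow{u\otimes1-1\otimes u}I(A)\otimes I(B)\xrightarrow{\ j\ }I(A\#B)\xrightarrow{\ p\ }\dots \]
whose degrees have odd sum.
\end{theorem}

We will use it through the next lemma.

\begin{lemma}\label{lem:sum}
Let $A$ and $B$ be marked pairs. Then:
\begin{enumerate}
\item $j$ induces an injection $\Ib(A)\otimes_{\C[v]}\Ib(B)\to\Ib(A\#B)$;
\item $\dim\Ib(A\#B)=2\dim\big(\Ib(A)\otimes_{\C[v]}\Ib(B)\big)$;
\item $\chi(\Ib(A\#B))=0$.
\end{enumerate}
In particular, $\dim\Ib(A\#T^3)$ is twice the number of blocks of $\Ib(A)$.
\end{lemma}

\begin{proof}
The maps $j$ and $p$ intertwine $u\otimes1$ with $u$, and they commute with the operators of the marked surfaces. So we may restrict the triangle to the simultaneous eigenspace of these operators which defines $\Ib(A\#B)$. The map $u\otimes1-1\otimes u$ is invertible on the part where $1\otimes u$ has eigenvalue $-2$, and we discard that part.

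What remains is an exact triangle relating $\Ib(A\#B)$ to the endomorphism $v\otimes1-1\otimes v$ of $\Ib(A)\otimes\Ib(B)$. Its cokernel is the tensor product over $\C[v]$, and its kernel has the same dimension in each parity. All three claims follow.
\end{proof}

\section{Cyclic modules from L-space knots}\label{sec:cyclic}

The goal of this section is to find marked pairs whose Floer homology is a single block of any prescribed length.

Let $K\subset S^3$ be a nontrivial knot with meridian $\mu$, and let $\hat\Sigma\subset S^3_0(K)$ be a capped-off Seifert surface of minimal genus. Write $B(K)$ for the pair $(S^3_0(K),\mu)$ marked by $\hat\Sigma$. We say that $K$ is an \emph{instanton L-space knot} if some positive surgery on it is an instanton L-space. We need two known results.

\begin{theorem}[{\cite[Proposition~7.4]{bs-lspace}}]\label{thm:bs}
If $K$ is a nontrivial instanton L-space knot, then every eigenspace of $\mu(\hat\Sigma)$ on $I^\#_\odd(S^3_0(K),\mu)$ has dimension at most $1$.
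\end{theorem}

\begin{theorem}[\cite{lim}; see {\cite[\S3]{bs-lspace}}]\label{thm:lim}
Up to sign, $\chi(\Ib(B(K)))$ is the constant coefficient $t_0(K)$ of
\[ \frac{\Delta_K(t)-1}{t-2+t^{-1}}, \]
where $\Delta_K$ is the symmetrized Alexander polynomial with $\Delta_K(1)=1$.
\end{theorem}

\begin{proposition}\label{prop:cyclic}
If $K$ is a nontrivial instanton L-space knot, then
\[ \Ib(B(K))\cong\C[v]/(v^{|t_0(K)|}), \]
and this module is supported in a single $\Z/2\Z$-grading.
\end{proposition}

\begin{proof}
The group $\Ib(B(K)\#T^3)$ is the $0$-eigenspace of $\mu(\hat\Sigma)$ on $I^\#(S^3_0(K),\mu)$. By Lemma~\ref{lem:sum}, the dimension of its odd part is the number of blocks of $\Ib(B(K))$. Theorem~\ref{thm:bs} therefore says that there is at most one block.

The even and odd parts of $\Ib(B(K))$ are submodules, so one of them is zero. Its dimension is then the absolute value of its Euler characteristic, which is given by Theorem~\ref{thm:lim}.
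\end{proof}

If $\Delta_K(t)=c_0+\sum_{k\geq1}c_k(t^k+t^{-k})$, then $t_0(K)=\sum_k kc_k$. The torus knot $T_{2,2n+1}$ has a positive lens space surgery \cite{moser}, so it is an instanton L-space knot, and
\[ t_0(T_{2,2n+1})=\sum_{k=1}^n(-1)^{n-k}k=\lceil n/2\rceil . \]
Taking $n=2b-1$, we obtain the following.

\begin{corollary}\label{cor:test}
For $b\geq1$, the marked pair $B_b=B(T_{2,4b-1})$ satisfies $\Ib(B_b)\cong\C[v]/(v^b)$, supported in a single $\Z/2\Z$-grading. \qed
\end{corollary}

\section{Connected sums with rational homology spheres}\label{sec:sums}

In this section we describe the blocks of $\Ib(Y\#B_b)$ when $Y$ is a rational homology sphere and $b$ is large. Throughout, $Y$ carries an arbitrary multicurve $\lambda$.

\subsection{The Euler characteristic}

The proof of the next lemma follows Scaduto's computation of $\chi(I^\#)$ in \cite{scaduto}.

\begin{lemma}\label{lem:euler}
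For every rational homology sphere $Y$ and every marked pair $B$,
\[ \chi(\Ib(Y\#B))=|H_1(Y;\Z)|\cdot\chi(\Ib(B)). \]
\end{lemma}

\begin{proof}
Write $f(Y,\lambda)=\chi(\Ib((Y,\lambda)\#B))$. Let $K$ be a nullhomologous knot in a rational homology sphere $Y'$, and let $\lambda$ lie in its exterior. We claim that
\begin{equation}\label{eq:f}
f(Y'_n(K),\lambda)=|n|\,f(Y',\lambda)\qquad\text{for all integers }n\neq0.
\end{equation}

Each triangle \eqref{eq:triangle} gives a relation $\pm f\pm f\pm f=0$ among its three terms. The signs do not depend on $B$. Taking $B=T^3$ shows that the orders of the three first homology groups satisfy the same relation, where an infinite order counts as zero.

Suppose first that $n=\pm1$, and consider the triangle containing $Y'$, $Y'_0(K)$, and $Y'_n(K)$. Adding a meridian of $K$ to $\lambda$ does not change its homology class in $Y'$ or in $Y'_n(K)$. We may thus arrange that the pair with underlying manifold $Y'_0(K)$ is admissible, and then $f$ vanishes on it by Lemma~\ref{lem:sum}(3). The other two manifolds have first homology of the same order, so they appear in the relation with opposite signs. This proves \eqref{eq:f} for $n=\pm1$.

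For $|n|\geq2$, use the triangle containing $Y'$, $Y'_n(K)$, and $Y'_{n'}(K)$, where $n'$ is adjacent to $n$ and $|n'|=|n|-1$. The three orders are positive, and that of $Y'_n(K)$ is the sum of the other two. So the same is true of the values of $f$. The multicurves in this triangle differ only by meridians of $K$, which are trivial in $Y'$, and \eqref{eq:f} follows by induction on $|n|$.

Applying \eqref{eq:f} to one component at a time proves the lemma for every rational homology sphere obtained by integer surgery on a link in $S^3$ whose pairwise linking numbers vanish. By a lemma of Ohtsuki \cite{ohtsuki}, any rational homology sphere $Y$ has this form after taking connected sums with suitable lens spaces $L(n,1)$. Each such sum is a surgery on an unknot, so it multiplies both $f$ and the order of $H_1$ by $|n|$. The lemma for $Y$ follows.
\end{proof}

\subsection{Long blocks}

We now come to the main point of the argument.

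\begin{proposition}\label{prop:long}
Let $Y$ be a rational homology sphere, and let $c\geq1$. For all sufficiently large $b$, the module $\Ib(Y\#B_b)$ has exactly $\dim I^\#(Y,\lambda)$ blocks, and at least $|H_1(Y;\Z)|$ of them have length at least $c$.
\end{proposition}

\begin{proof}
Write $M_b=\Ib(Y\#B_b)$, $d=\dim I^\#(Y,\lambda)$, and $m=|H_1(Y;\Z)|$.

We first apply Lemma~\ref{lem:sum}(2) to both sides of
\[ (Y\#B_b)\#T^3\cong(Y\#T^3)\#B_b. \]
Since $v=0$ on $I^\#(Y,\lambda)$, this gives
\[ \dim M_b/vM_b=\dim\big(I^\#(Y,\lambda)\otimes_{\C[v]}\C[v]/(v^b)\big)=d. \]
So $M_b$ has $d$ blocks.

Next, we apply the same lemma to both sides of
\[ (Y\#B_b)\#B_a\cong(Y\#B_a)\#B_b, \]
and obtain
\[ \dim M_b/v^aM_b=\dim M_a/v^bM_a. \]
Fix $a>dc$, and suppose that $b\geq\dim M_a$. The right side is then $\dim M_a$, which is at least $ma$ by Lemma~\ref{lem:euler} and Corollary~\ref{cor:test}. If fewer than $m$ blocks of $M_b$ had length at least $c$, then the left side would be at most
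\[ (m-1)a+dc<ma, \]
a contradiction.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

The purpose of this section is to prove Theorem~\ref{thm:vanishing}. We first establish a version for 4-manifolds with boundary, and then glue.

\subsection{Maps induced by a 4-manifold with boundary}

Let $W$ be a connected 4-manifold whose boundary is a rational homology sphere $Y$, and let $\nu\subset W$ be a surface with $\partial\nu=\lambda$. For any admissible pair $A$, the boundary connected sum of $W$ with $A\times[0,1]$, taken along $A\times\{1\}$, is a cobordism from $A$ to $Y\#A$. Each $z\in\bA(W)$ therefore determines a map
\[ F^z_A:I(A)\to I(Y\#A). \]
If $A$ is marked, this restricts to a $\C[v]$-linear map $\Ib(A)\to\Ib(Y\#A)$.

\begin{lemma}\label{lem:torsion}
Suppose $W$ contains a closed, connected surface $R$ with $R\cdot R=0$ and $\nu\cdot R$ odd. Then there is an integer $N$, depending only on $R$, with the following property. If $z$ is a polynomial in classes represented by cycles disjoint from $R$, then $v^NF^z_A=0$ on $\Ib(A)$ for every marked pair $A$.
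\end{lemma}

\begin{proof}
The boundary of a tubular neighborhood $R\times D^2$ is an admissible pair. Choose $N$ so that $(u^2-4)^N=0$ on its Floer homology. The map $(u^2-4)^NF^z_A$ is obtained by inserting $(x^2-4)^Nz$, and we may place the factor $(x^2-4)^N$ inside $R\times D^2$. Cutting along $R\times S^1$ then shows that this map is zero. Finally, $u+2$ is invertible on $\Ib(Y\#A)$.
\end{proof}

The next lemma lets us study $F^z_A$ for an arbitrary $A$ by means of a cyclic module.

\begin{lemma}\label{lem:transfer}
Let $A$ be an admissible pair with no marked surfaces, and choose $k$ so that $v^k$ annihilates both $\Ib(A)$ and $\Ib(Y\#A)$. Let $B$ be a marked pair such that $\Ib(B)$ is a single block of length at least $k$, with generator $\beta$. If $z$ has pure parity and
\[ F^z_B(\beta)\in v^k\,\Ib(Y\#B), \]
then $F^z_A$ vanishes on $\Ib(A)$.
\end{lemma}

\begin{proof}
Let $\alpha\in\Ib(A)$ have pure parity. Attaching two 1-handles to the outgoing boundary of
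\[ W\sqcup(A\times[0,1])\sqcup(B\times[0,1]) \]
gives a connected cobordism from $A\sqcup B$ to $Y\#A\#B$. After a handleslide, we may join $W$ first to either one of the two cylinders. Hence
\[ j\big(F^z_A(\alpha)\otimes\beta\big)=\pm\, j\big(\alpha\otimes F^z_B(\beta)\big). \]
Write $F^z_B(\beta)=v^k\gamma$. The right side is then $\pm j(v^k\alpha\otimes\gamma)=0$. By Lemma~\ref{lem:sum}(1), the element $F^z_A(\alpha)\otimes\beta$ is zero in
\[ \Ib(Y\#A)\otimes_{\C[v]}\Ib(B). \]
Since $\Ib(B)$ has length at least $k$, tensoring with $\beta$ is an isomorphism from $\Ib(Y\#A)$ to this module. Thus $F^z_A(\alpha)=0$.
\end{proof}

\begin{proposition}\label{prop:relative}
Suppose that $I^\#_\odd(Y,\lambda)=0$, and let $R$ and $z$ be as in Lemma~\ref{lem:torsion}. Then $F^z_A=0$ for every admissible pair $A$.
\end{proposition}

\begin{proof}
We may assume that $z$ is homogeneous. Let $N$ and $k$ be as in Lemmas~\ref{lem:torsion} and \ref{lem:transfer}. By \eqref{eq:dim} and Proposition~\ref{prop:long}, there is some $b\geq k$ for which \emph{every} block of $\Ib(Y\#B_b)$ has length at least $N+k$. In such a module, the kernel of $v^N$ lies in the image of $v^k$.

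Lemma~\ref{lem:torsion} now shows that $B=B_b$ satisfies the hypothesis of Lemma~\ref{lem:transfer}. So $F^z_A$ vanishes on the $2$-eigenspace of $u$. Since $F^z_A$ is homogeneous for the $\Z/8\Z$-gradings, the symmetry following Theorem~\ref{thm:eigenvalues} shows that it also vanishes on the $(-2)$-eigenspace.
\end{proof}

\subsection{Closed 4-manifolds}\label{ssec:closed}

Let $X$ and $w$ be as in \eqref{eq:split}. Since $Y$ is a rational homology sphere, the intersection form of each $X_i$ is nondegenerate, and
\[ H_q(X;\C)=H_q(X_1;\C)\oplus H_q(X_2;\C)\qquad\text{for }q=1,2. \]
We begin by blowing up once on each side, and adding both exceptional classes to $w$. By \eqref{eq:blowup}, it suffices to prove Theorem~\ref{thm:vanishing} for the result. We may therefore assume that $b_2(X_i)\geq2$, and that $w$ is odd on some class in $H_2(X_i;\Z)$, for $i=1,2$.

Call a class $h\in H_2(X_i;\Z)$ \emph{good} if there is some $R\in H_2(X_i;\Z)$ such that
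\[ R\cdot R>0,\qquad w(R)\text{ is odd},\qquad h\cdot R=0. \]

\begin{lemma}\label{lem:dense}
The good classes are Zariski dense in $H_2(X_i;\C)$.
\end{lemma}

\begin{proof}
Choose $R_0$ with $w(R_0)$ odd, and an integral class $S$ of positive square which is not proportional to $R_0$. For all large $n$, the class $R_0+2nS$ has positive square, and $w$ is odd on it. The orthogonal complements of these classes are infinitely many distinct rational hyperplanes, and all of their integral points are good. A polynomial which vanishes at all of these points is zero.
\end{proof}

Now fix good classes $h_1$ and $h_2$, with corresponding classes $R_1$ and $R_2$. Let $\bA_i\subset\bA(X_i)$ be the subalgebra generated by $x$, $h_i$, and $H_1(X_i;\C)$.

Represent $R_i$ by a connected surface in $X_i$. Since $h_i\cdot R_i=0$, we can add tubes to a surface representing $h_i$ so as to make it disjoint from $R_i$. Then blow up $R_i\cdot R_i$ points on $R_i$, leaving $w$ unchanged, and replace $R_i$ by its proper transform. By \eqref{eq:blowup}, this does not alter $D^w_X(z_1z_2)$ for $z_i\in\bA_i$. Each $R_i$ now has square zero and odd pairing with $w$, so Lemma~\ref{lem:torsion} applies to $X_i$ and to every $z_i\in\bA_i$.

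Let $A=R_2\times S^1$ be the boundary of a tubular neighborhood of $R_2$, and let $\theta\in I(A)$ be the relative invariant of that neighborhood. Join this neighborhood to $X_1$ along an arc in $X_2$ which misses the cycles representing $\bA_2$. The result is a submanifold with boundary $Y\#A$, whose relative invariant with $z_1$ inserted is $F^{z_1}_A(\theta)$. Its complement, with $z_2$ inserted, defines a functional $\psi^{z_2}$ on $I(Y\#A)$. Absorbing the normalizing constant into $\psi^{z_2}$, we have
\begin{equation}\label{eq:glue}
D^w_X(z_1z_2)=\psi^{z_2}\big(F^{z_1}_A(\theta)\big),\qquad z_i\in\bA_i.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Fix exponents $n,d_1,d_2\geq0$ and elements $\gamma_i\in\Lambda^*H_1(X_i;\C)$. The expression
\[ D^w_X\big(x^n\gamma_1h_1^{d_1}\,\gamma_2h_2^{d_2}\big) \]
is a polynomial function of $(h_1,h_2)$. It vanishes whenever $h_1$ and $h_2$ are good, by \eqref{eq:glue} and Proposition~\ref{prop:relative}. So it vanishes identically, by Lemma~\ref{lem:dense}. Elements of this form span $\bA(X)$.
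\end{proof}

\section{A rank inequality}\label{sec:rank}

In this section we prove Theorem~\ref{thm:rank}. The idea is that the invariants of $X_1$ are carried by short blocks of one parity in $\Ib(Y\#B_b)$, and those of $X_2$ by short blocks of the other parity.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $r$ be the rank of $(a_{K_1,K_2})$. We may assume $r>0$, so that $b^+(X)$ is odd. A blow-up replaces the matrix by its tensor product with a nonzero row or column vector, so the initial blow-ups of \S\ref{ssec:closed} do not change $r$.

By Lemma~\ref{lem:dense}, we can choose good classes $h_i$ on which the distinct restrictions $K_i$ of the basic classes take distinct values. Consider the bilinear form
\[ \langle P,Q\rangle=D^w_X\big((1+\tfrac x2)P(h_1)Q(h_2)\big) \]
on polynomials in one variable. The power series $e^{s^2(h_i\cdot h_i)/2+sK_i(h_i)}$, for distinct $K_i$, are linearly independent. So \eqref{eq:structure} shows that this form has rank $r$. Choose polynomials $P_1,\dots,P_r$ and $Q_1,\dots,Q_r$ with $\langle P_m,Q_n\rangle=\delta_{mn}$.

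Let $A$, $\theta$, and $\psi$ be as in \eqref{eq:glue}. The component $\theta_+$ of $\theta$ in $\Ib(A)$ is $\pi(u)\theta$, for some polynomial $\pi$ with $\pi(2)=1$ and $\pi(-2)=0$. Given $f_1,\dots,f_r\in\C[v]$, set
\[ z=\sum_m f_m(x-2)P_m(h_1). \]
Since $X$ has simple type, \eqref{eq:glue} gives
\begin{equation}\label{eq:detect}
\psi^{Q_n(h_2)}\big(F^z_A(\theta_+)\big)=D^w_X\big(\pi(x)\,z\,Q_n(h_2)\big)=\tfrac12f_n(0).
\end{equation}

Let $N$ and $k$ be as in Lemmas~\ref{lem:torsion} and \ref{lem:transfer}. Take $b\geq k$, write $B=B_b$ and $M=\Ib(Y\#B)$, and let $\beta$ generate $\Ib(B)$. The elements
\[ \sigma_m=F^{P_m(h_1)}_B(\beta),\qquad m=1,\dots,r, \]
all lie in the same graded summand $M_\epsilon$ of $M$. If $\sum_m f_m(v)\sigma_m\in v^kM$, then Lemma~\ref{lem:transfer} and \eqref{eq:detect} imply that $f_n(0)=0$ for all $n$. Thus the $\sigma_m$ span a submodule of $M_\epsilon/v^kM_\epsilon$ which cannot be generated by fewer than $r$ elements.

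By Lemma~\ref{lem:torsion}, each $\sigma_m$ is killed by $v^N$. Its component in any block of length at least $N+k$ therefore lies in $v^kM$. So the submodule above is contained in the image of the remaining blocks. As $\C[v]$ is a principal ideal domain, $M_\epsilon$ must have at least $r$ blocks of length less than $N+k$.

Now exchange the roles of $X_1$ and $X_2$, and use $-B$ in place of $B$. This is allowed because $\Ib(-B)=\Ib(B)^*$ is again a single block of length $b$. For $b$ large we obtain $r$ elements of
\[ \Ib\big((-Y)\#(-B)\big)=M^* \]
with the analogous properties, for constants $N'$ and $k'$ independent of $b$. These functionals factor through maps $G:M\to\Ib(B)$ induced by the cobordism built from $X_2$, turned around.

The composite of the cobordisms built from $X_1$ and $X_2$ is $X\#(B\times[0,1])$. By \eqref{eq:degree} its degree is $-3b^+(X)$, which is odd. Since $\Ib(B)$ lies in a single parity, each $G$ vanishes on $M_\epsilon$. The functionals thus belong to $(M_{\epsilon+1})^*$, and the previous argument shows that $M_{\epsilon+1}$ has at least $r$ blocks of length less than $N'+k'$.

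Finally, apply Proposition~\ref{prop:long} with $c=\max(N+k,N'+k')$. For large $b$, the module $M$ has at least $|H_1(Y;\Z)|$ blocks besides the $2r$ short ones we have found. Hence
\[ \dim I^\#(Y,\lambda)\geq|H_1(Y;\Z)|+2r, \]
and the theorem follows from \eqref{eq:dim}.
\end{proof}

\section{Symplectic fillings and taut foliations}\label{sec:symplectic}

In this section we deduce Theorems~\ref{thm:fillings} and \ref{thm:foliations}. We need to know that symplectic 4-manifolds have nonzero Donaldson invariants. This was announced in \cite[\S7.9]{km-excision}, and proved by Sivek \cite{sivek} when $b_1=0$. Since a filling may have positive first Betti number, we explain how the general case follows from his results.

\begin{proposition}\label{prop:symplectic}
Let $X$ be a closed, connected symplectic 4-manifold with $b^+(X)>1$, and let $w\in H^2(X;\Z)$. Then there are a blow-up $\tilde X$ of $X$ and a class $\tilde w$, equal to $w$ or to the sum of $w$ and an exceptional class, such that $D^{\tilde w}_{\tilde X}\neq0$.
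\end{proposition}

\begin{proof}
By \cite{donaldson-pencils,smith}, some blow-up $\tilde X$ admits a relatively minimal Lefschetz fibration over $S^2$, with fiber $\Sigma$ of genus $g\geq8$, for which the exceptional spheres are sections. Choose $\tilde w$ so that $\tilde w(\Sigma)$ is odd, and let $X^\circ$ be the complement of a neighborhood of a fiber.

By \cite[Theorem~4.1]{sivek}, there is a relatively minimal fiber sum $Z$ of $\tilde X$ with another Lefschetz fibration such that $H_1(Z;\Z)=0$, $b^+(Z)>1$, $Z$ has simple type, and $\tilde w|_{X^\circ}$ extends to a class $w'$ on $Z$. By \cite[Theorem~1.2]{sivek}, the coefficient of $e^{(2g-2)t}$ in
\[ D^{w'}_Z\big((1+\tfrac x2)e^{t\Sigma}\big) \]
is nonzero.

Cutting $Z$ along $\partial X^\circ$ shows that the relative invariant of $X^\circ$ has a nonzero component in the $(2g-2,2)$-eigenspace of $(\mu(\Sigma),u)$. Cutting $Z$ along the boundary of a neighborhood of a fiber shows the same for $\Sigma\times D^2$. These two eigenspaces are dual to each other, and they are one-dimensional by Theorem~\ref{thm:eigenvalues}. The two components therefore pair nontrivially. Since $\tilde X=X^\circ\cup(\Sigma\times D^2)$, it follows that $D^{\tilde w}_{\tilde X}$ is nonzero on some polynomial in $x$ and $\Sigma$.
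\end{proof}

\begin{proposition}\label{prop:fill}
Let a rational homology sphere $Y$ be a boundary component of a connected weak symplectic filling $W$, and let $\lambda\subset Y$ be dual to the restriction of a class in $H^2(W;\Z)$. If $b^+(W)>0$ or $\partial W$ is disconnected, then $I^\#_\odd(Y,\lambda)\neq0$.
\end{proposition}

\begin{proof}
By \cite{eliashberg,etnyre}, we can cap off the components of $\partial W$ to obtain a closed symplectic manifold $X$. We use the construction described in \cite[Theorem~8 and Lemma~12]{km-p}. In it, each cap contains the fiber of a symplectic Lefschetz fibration, and the restriction map $H^2(X;\Z)\to H^2(W;\Z)$ is surjective. Choose $w\in H^2(X;\Z)$ whose restriction to $Y$ is dual to $\lambda$.

Let $X_2$ be the cap attached to $Y$, and let $X_1$ be the rest of $X$. Both have nondegenerate intersection forms. The fiber in $X_2$ is symplectic, so it is a nontorsion class of square zero, and hence $b^+(X_2)>0$. If $\partial W$ is disconnected, the same reasoning applied to another cap shows that $b^+(X_1)>0$. Otherwise $X_1=W$, and $b^+(X_1)>0$ by assumption.

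The manifold $\tilde X$ of Proposition~\ref{prop:symplectic} still splits along $Y$ as in \eqref{eq:split}, and $\tilde w|_Y=w|_Y$. Since $D^{\tilde w}_{\tilde X}\neq0$, Theorem~\ref{thm:vanishing} implies that $I^\#_\odd(Y,\lambda)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fillings}]
Apply Proposition~\ref{prop:fill} with $\lambda$ empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:foliations}]
A coorientable taut foliation makes $W=Y\times[-1,1]$ into a weak symplectic filling of $Y\sqcup-Y$. This is due to Eliashberg and Thurston \cite{et} for smooth foliations, and to Bowden \cite{bowden} and Kazez--Roberts \cite{kr} in general. Every class in $H^2(Y;\Z)$ extends over $W$. Proposition~\ref{prop:fill} thus gives $I^\#_\odd(Y,\lambda)\neq0$ for every $\lambda$, and we conclude by \eqref{eq:dim}.
\end{proof}

\end{document}
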